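# Every Reeb flow on a closed three-manifold has two or infinitely many periodic orbits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the two-or-infinity conjecture: every contact form on a closed connected three-manifold has either exactly two or infinitely many simple Reeb orbits. We assume neither that the form is nondegenerate nor that the first Chern class is torsion. The proof uses a Dehn surgery along closed orbits that, below any prescribed period, creates no long simple orbits. The surgery makes the Chern class torsion and records the presence of a third orbit in first homology. Embedded contact homology then gives a contradiction.

## 1. Introduction

Let $\lambda$ be a smooth contact form on a closed connected three-manifold $Y$, and let $\xi=\ker\lambda$. An *orbit* is a closed orbit of the Reeb flow. It is *simple* if it is embedded.

### Previous results

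Taubes [T1] proved that there is always an orbit. Cristofaro-Gardiner and Hutchings [CH] proved that there are at least two simple orbits. Irrational ellipsoids have exactly two.

The two-or-infinity conjecture says that no other finite number occurs. It goes back to Hofer, Wysocki and Zehnder [HWZ] for the standard three-sphere, and appears in general as [CHP, Question 1.3]. It was known under each of the following hypotheses:

- $\lambda$ is nondegenerate and $c_1(\xi)$ is torsion (Cristofaro-Gardiner, Hutchings and Pomerleano [CHP]);
- $\lambda$ is nondegenerate (Colin, Dehornoy and Rechtman [CDR]);
- $c_1(\xi)$ is torsion (Cristofaro-Gardiner, Hryniewicz, Hutchings and Liu [CHHL2]).

In the remaining case, the known general lower bound was three simple orbits [CHP, Theorem 1.7]. The problem is recorded as open in [CHHL2, §1.4] and [H4, §1.5]; see also [ÇGG, Remark 1.1].

### New results

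**Theorem A.** *Every contact form on a closed connected three-manifold has either exactly two or infinitely many simple Reeb orbits.*

We prove a stronger statement, which also applies to flows with infinitely many orbits.

**Theorem B.** *Let $\lambda$ be a contact form on a closed connected three-manifold. Suppose that the periods of its simple orbits are bounded, and that only finitely many simple orbits have a linearized return map with non-real eigenvalues. Then either every Reeb trajectory is closed, or there are exactly two simple orbits.*

**Corollary C.** *A contact form on a closed connected three-manifold $Y$ has infinitely many simple orbits if $Y$ is neither $S^3$ nor a lens space, or if $\xi$ is overtwisted, or if some orbit is degenerate or hyperbolic.*

**Corollary D.** *For a real-analytic contact form on a closed connected three-manifold, either every trajectory is closed, or there are exactly two simple orbits, or there are simple orbits of arbitrarily large period.*

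### Method and credits

Our starting point is a device used by Kutluhan and Sivek [KS, §§2.4, 3] for sutured embedded contact homology (ECH). One closes up a manifold with boundary using an explicit contact solid torus, and controls the new orbits only below a period that tends to infinity. Their closures have volume tending to infinity. We construct closures of the complement of a link of orbits that have bounded size, so that the Weyl law for ECH applies uniformly.

Suppose that $\lambda$ is a counterexample to Theorem B. We choose at least three simple orbits and alter the flow in shrinking neighbourhoods so that it is a rigid rotation near each. We then replace each orbit by a fixed solid torus with a linear flow. This gives a sequence of contact forms on a single manifold $M$.

The surgery slopes can be chosen so that the Chern class is torsion and $\dim H_1(M;\mathbb F_3)\ge2$. On the other hand, ECH produces an annular global surface of section for a small perturbation of one of these forms. This forces $\dim H_1(M;\mathbb F_3)\le1$.

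The search for the annulus in Section 4 follows the strategy of [CHP] and [CHHL2, §3]. Our count of "excursions" reorganizes the "score" argument of [CHHL2]. We give a full proof because our forms do not converge smoothly on $M$.

The main new ingredient is the surgery argument of Section 5. At the level of contact structures, the surgery is a transverse surgery [G] built from a contact cut [L]. The local alteration is in the spirit of Katok's slow-down [K]. The proof does not use the main theorems of [CDR] or [CHHL2], Franks's theorem on annulus maps, or holomorphic curves asymptotic to degenerate orbits.

## 2. Tame sequences

Write $\mathcal A(\gamma)$ for the period of an orbit $\gamma$. Given a trivialization $\tau$ of $\xi$ along $\gamma$, let $\theta_\tau(\gamma)\in\mathbb R$ be the rotation number, in full turns, of the linearized flow acting on rays. It depends continuously on the linearized flow, and $\theta_\tau(\gamma^m)=m\theta_\tau(\gamma)$.

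Its class $\theta(\gamma)\in\mathbb R/\mathbb Z$ is independent of $\tau$. This class is $0$ if the linearized return map has positive eigenvalues, and $1/2$ if it has negative eigenvalues. Otherwise the eigenvalues are $e^{\pm2\pi i\theta(\gamma)}$. We write $\|\theta\|$ for the distance from $\theta$ to $0$ in $\mathbb R/\mathbb Z$.

If $c_1(\xi)$ is torsion, there is a *rational framing*, meaning a nowhere zero section $\zeta$ of $\xi^{\otimes d}$ for some $d\ge1$. Only its homotopy class matters. The number
$$\operatorname{rot}_\zeta(\gamma)=\theta_\tau(\gamma)-\tfrac1d\operatorname{wind}_\tau(\zeta|_\gamma)$$
is independent of $\tau$.

**Definition.** A sequence $(\lambda_k)$ of contact forms on a closed three-manifold is *tame* if there are constants $0<b<B$ and a finite set $\Theta\subset\mathbb R/\mathbb Z$ with the following property. For all $L,\eta>0$ and all sufficiently large $k$, every simple orbit $\gamma$ of $\lambda_k$ with $\mathcal A(\gamma)\le L$ satisfies
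$$b\le\mathcal A(\gamma)\le B,\qquad \operatorname{dist}(\theta(\gamma),\Theta)\le\eta .$$
A tame sequence has *bounded rotation* if there are rational framings $\zeta_k$ of $\ker\lambda_k$ and a constant $D$ such that, for all large $k$, every simple orbit of period at most $B$ has $|\operatorname{rot}_{\zeta_k}(\gamma)|\le D$.

Under the hypotheses of Theorem B, the constant sequence $(\lambda)$ is tame. The next lemma is classical; compare [SS].

**Lemma 2.1.** *Let $\lambda_j\to\lambda$ in $C^2$ be contact forms, and let $\gamma_j$ be simple orbits of $\lambda_j$ with bounded periods. A subsequence converges, together with its periods and linearized flows, to a cover $\gamma^d$ of a simple orbit $\gamma$ of $\lambda$. Either $d=1$, or $\theta(\gamma)$ has order exactly $d$ in $\mathbb R/\mathbb Z$.*

*Proof.* The Reeb fields converge in $C^1$, which gives the first statement.

On a disc transverse to $\gamma$, the return maps $f_j$ converge in $C^1$. Let $P$ be the derivative of the limit at the point $0$ corresponding to $\gamma$. The orbit $\gamma_j$ gives a point $x_j\to0$ of minimal period $d$ for $f_j$.

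Let $e<d$ divide $d$, and put $v_j=f_j^e(x_j)-x_j\ne0$. Then
$$\sum_{i=0}^{d/e-1}\big(f_j^{ie}(x_j+v_j)-f_j^{ie}(x_j)\big)=0 .$$
Dividing by $|v_j|$ and passing to a limit shows that $\sum_iP^{ie}$ is singular. So $P$ has an eigenvalue whose order divides $d$ but not $e$. The two eigenvalues are mutually inverse and so have the same order. Since $e$ was arbitrary, this order is $d$. ∎

**Lemma 2.2.**

1. *If the constant sequence $(\lambda)$ is tame and $\lambda_k'\to\lambda$ in $C^2$, then $(\lambda_k')$ is tame.*
2. *If $(\lambda_k)$ is tame with bounded rotation, then so is $\lambda_k'=g_k\lambda_k$, provided the functions $g_k$ tend to $1$ sufficiently fast in $C^2$.*

*Proof.* In case 1 put $\lambda_k=\lambda$. Lemma 2.1 gives the following for any $L,\eta$ and all large $k$. Each simple orbit of $\lambda_k'$ of period at most $L$ has period and rotation number within $\eta$ of those of some $\gamma^d$. Here $\gamma$ is a simple orbit of $\lambda_k$, and $d$ is $1$ or the order of $\theta(\gamma)$. In case 2 we arrange this by imposing it on $g_k$ with $L=k$ and $\eta=1/k$, and we impose the same closeness for $\operatorname{rot}_{\zeta_k}$.

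Take $\eta<\min(1,b/2)$. For large $k$ we have $d\le(L+1)/b$. Only finitely many elements of $\mathbb R/\mathbb Z$ have order at most $(L+1)/b$. So if $d>1$ and $k$ is large, tameness forces $\theta(\gamma)\in\Theta$.

Hence $d\le d_0$, the largest order of a torsion element of $\Theta\cup\{0\}$. Also $\theta(\gamma^d)=0$ when $d>1$. The conclusion holds with the data $b/2$, $d_0B+1$, $\Theta\cup\{0\}$ and $d_0D+1$. ∎

## 3. Input from embedded contact homology

In this section $\lambda$ is a nondegenerate contact form on a closed connected three-manifold $M$. Let $J$ be a generic $\lambda$-compatible almost complex structure on $\mathbb R_s\times M$. Our conventions follow [H3] and [CHP, §2].

A simple orbit is either elliptic, with $\theta$ irrational, or hyperbolic, with $\theta\in\{0,1/2\}$. Its covers have Conley–Zehnder index $\mathrm{CZ}_\tau(\gamma^m)=\lfloor m\theta_\tau\rfloor+\lceil m\theta_\tau\rceil$. We use this formula also for $m=0$.

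An *orbit set* $\alpha$ is a finite set of pairs $(\gamma,m)$ of distinct simple orbits and positive multiplicities. Its action is $\mathcal A(\alpha)=\sum m\mathcal A(\gamma)$. It is a *generator* if all its hyperbolic orbits have multiplicity one.

The ECH index of a holomorphic current $\mathcal C$ from $\alpha$ (at $s=+\infty$) to $\beta$ is
$$I(\mathcal C)=c_\tau(\mathcal C)+Q_\tau(\mathcal C)+\sum_{(\gamma,m)\in\alpha}\sum_{j=1}^m\mathrm{CZ}_\tau(\gamma^j)-\sum_{(\gamma,m)\in\beta}\sum_{j=1}^m\mathrm{CZ}_\tau(\gamma^j).$$
It is additive and depends only on the relative homology class. The Fredholm index of a curve $C$ is
$$\operatorname{ind}(C)=-\chi(C)+2c_\tau(C)+\sum_{\text{positive ends}}\mathrm{CZ}_\tau-\sum_{\text{negative ends}}\mathrm{CZ}_\tau .$$

Let $\Lambda^+_\theta(m)$ be the upper boundary of the convex hull of the lattice points $(x,y)$ with $0\le x\le m$ and $y\le\theta x$. Let $p^+_\theta(m)$ be the multiset of horizontal lengths of its primitive edges. Put $p^-_\theta(m)=p^+_{-\theta}(m)$, which is described in the same way by a convex path $\Lambda_\theta^-(m)$ above the line.

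These partitions of $m$ depend only on $\theta$ modulo $\mathbb Z$, and $p^\pm_\theta(0)$ is empty. For hyperbolic orbits all parts are at most $2$.

We use the following published results.

**(E1) Low index** [H3, Proposition 3.7]. We have $I(\mathcal C)\ge0$, with equality exactly for unions of trivial cylinders with multiplicities. Suppose that $I(\mathcal C)=1$, or that $I(\mathcal C)=2$ and $\alpha,\beta$ are generators. Then $\mathcal C=\mathcal T+C$, where $\mathcal T$ consists of trivial cylinders. The curve $C$ is embedded, has multiplicity one, contains no trivial cylinder and is disjoint from $\mathcal T$. It satisfies $\operatorname{ind}(C)=I(C)=I(\mathcal C)$.

**(E2) Partition conditions** [H3, §3.9]. For $C$ as in (E1), suppose that its positive (respectively negative) ends at covers of $\gamma$ have total multiplicity $m$. Then their multiplicities form $p^+_{\theta(\gamma)}(m)$ (respectively $p^-_{\theta(\gamma)}(m)$).

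**(E3) The $U$ map** [HT, §2.5]. Fix $z\in M$ on no orbit. The map $U$ on ECH with $\mathbb F_2$ coefficients is induced by a chain map counting currents with $I=2$ between generators that pass through $(0,z)$. We call these *$U$-curves*. For a $U$-curve, the curve $C$ in (E1) is connected.

**(E4) Spectral invariants.** The homology and its $U$ map depend only on the contact structure [T2]. A nonzero class $\sigma$ has a spectral invariant $c_\sigma(\lambda)$, the least $L$ such that $\sigma$ is represented by a sum of generators of action at most $L$. It extends continuously to degenerate forms, and $c_\sigma(f\lambda)\le(\max f)\,c_\sigma(\lambda)$ for positive functions $f$ [H2]. If $c_1(\xi)$ is torsion, there are nonzero homogeneous classes $\sigma_1,\sigma_2,\dots$ with $U\sigma_{j+1}=\sigma_j$ [CHP, §2.4] and
$$c_{\sigma_j}(\lambda)^2/j\longrightarrow 2\int_M\lambda\wedge d\lambda$$
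by [CHR, Theorem 1.3].

**(E5) Global surfaces of section** ([CHP, Proposition 3.2 and its proof], for cylinders). Let $C$ be a cylinder with $\operatorname{ind}(C)=2$, a positive end at $\gamma_+^{m_+}$ and a negative end at $\gamma_-^{m_-}$, where $\gamma_\pm$ are simple and elliptic. Let $\mathcal M_C$ be its component of the moduli space. Suppose that:

- every curve in $\mathcal M_C$ is embedded;
- $\gcd(m_+,\lfloor m_+\theta(\gamma_+)\rfloor)=\gcd(m_-,\lceil m_-\theta(\gamma_-)\rceil)=1$;
- $\mathcal M_C/\mathbb R$ is compact.

Then $C$ projects to a global surface of section. In particular, $M\setminus(\gamma_+\cup\gamma_-)$ is the mapping torus of an orientation-preserving diffeomorphism of an open annulus.

We need three consequences. The first is contained in [H1, Proposition 7.1]; we recall the argument.

**Lemma 3.1.** *Let $\mathcal C=\mathcal T+C$ be a $U$-curve from $\alpha$ to $\beta$. Let $\gamma$ have multiplicity $m$ in $\alpha$ and $m'$ in $\mathcal T$. Then $p^+_{\theta(\gamma)}(m)$ is the disjoint union of $p^+_{\theta(\gamma)}(m')$ and the multiplicities of the positive ends of $C$ at $\gamma$. The same holds for $\beta$, $p^-$ and negative ends.*

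*Proof.* For an orbit $\gamma$ in $\mathcal T$, let $n_\pm$ be the total multiplicities of the positive and negative ends of $C$ there. If $\gamma$ is hyperbolic, then $n_\pm=0$ and there is nothing to prove.

Write $\theta=\theta_\tau(\gamma)$. A positive end of multiplicity $q$ winds at most $\lfloor q\theta\rfloor$ times around $\gamma$, and a negative end winds at least $\lceil q\theta\rceil$ times. Since $C$ misses $\mathbb R\times\gamma$, the relative intersection formula gives
$$Q_\tau(C,\mathbb R\times\gamma)\ge\lceil n_-\theta\rceil-\lfloor n_+\theta\rfloor .$$
Therefore
$$0=\tfrac12\big(I(\mathcal C)-I(C)\big)\ge\sum_\gamma\sum_{j=1}^{m'}\Big(\big[\lfloor(n_++j)\theta\rfloor-\lfloor n_+\theta\rfloor-\lfloor j\theta\rfloor\big]+\big[\lceil n_-\theta\rceil+\lceil j\theta\rceil-\lceil(n_-+j)\theta\rceil\big]\Big).$$
Every square bracket is nonnegative, so every one vanishes.

It follows that the path $\Lambda^+_\theta(n_+)$ followed by $\Lambda_\theta^+(m')$ lies on or above every lattice point under the line $y=\theta x$ with $0\le x\le m$. This path is concave at the junction $P$. Otherwise, if $v$ and $v'$ are the edges just before and after $P$, the lattice point $P-v+v'$ would lie above the path and under the line.

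So the path is $\Lambda^+_\theta(m)$, and (E2) finishes the proof. The negative case is symmetric. ∎

The next facts are of the kind used in the score argument of [CHHL2].

**Lemma 3.2.** *Let $\theta$ be irrational.*

1. *For $m\ge2$, the number $1$ belongs to exactly one of $p^+_\theta(m)$ and $p^-_\theta(m)$.*
2. *If $m\ge3$ and these two partitions are $(m)$ and $(m-1,1)$, in either order, then $1/m<\|\theta\|<1/(m-1)$.*

*Proof.* Take $\theta\in(0,1)$. The edges of $\Lambda^+_\theta(m)$ have slopes in $[0,1)$. So $1\in p^+_\theta(m)$ exactly when the last edge is $(1,0)$, that is, when the interval $((m-1)\theta,m\theta)$ contains no integer. Symmetrically, $1\in p^-_\theta(m)$ exactly when the last edge of $\Lambda_\theta^-(m)$ is $(1,1)$, that is, when this interval contains an integer. This proves part 1.

For part 2 we may assume, replacing $\theta$ by $1-\theta$ if necessary, that $p^+_\theta(m)=(m)$. Put $j=\lfloor m\theta\rfloor$. Then $\Lambda_\theta^+(m)$ is the primitive segment from $(0,0)$ to $(m,j)$. The first edge of $\Lambda_\theta^-(m)$ is the primitive segment from $(0,0)$ to $(m-1,j)$.

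No lattice point lies strictly between the two paths. So the triangle with these three vertices contains no other lattice point. Its area is $j/2$, and Pick's theorem gives $j=1$. Hence $(m-1)\theta<1<m\theta$. ∎

Now fix a rational framing $\zeta$, and set
$$F(\alpha)=\sum_{(\gamma,m)\in\alpha}\Big(\mathrm{CZ}_\tau(\gamma^m)-\tfrac{2m}{d}\operatorname{wind}_\tau(\zeta|_\gamma)\Big).$$
Then
$$|F(\alpha)|\le\sum_{(\gamma,m)\in\alpha}\big(2m|\operatorname{rot}_\zeta(\gamma)|+1\big).\tag{3.1}$$
The following identity is equivalent to the formula for the $J_0$ index used in [HT, CHP].

**Lemma 3.3.** *Let $\mathcal T+C$ be a $U$-curve from $\alpha$ to $\beta$, where $C$ has genus $g$ and $e$ ends. Let $\nu$ be the number of simple orbits in $\alpha$ but not in $\mathcal T$, plus the number in $\beta$ but not in $\mathcal T$. Then*
$$2g+2e-\nu=4-F(\alpha)+F(\beta).$$

*Proof.* Suppose that $C$ has $r\ge1$ positive ends at $\gamma$, and use the notation of Lemma 3.1. The Conley–Zehnder indices of these ends sum to
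$$\mathrm{CZ}_\tau(\gamma^m)-\mathrm{CZ}_\tau(\gamma^{m'})+\big(r-\mathbf 1_{m'=0}\big).$$
For elliptic $\gamma$, this holds because their multiplicities $q$ satisfy $\sum\lfloor q\theta\rfloor=\lfloor m\theta\rfloor-\lfloor m'\theta\rfloor$. For hyperbolic $\gamma$, it holds because $r=m=1$ and $m'=0$. For negative ends the same formula holds, with the sign of the last parenthesis reversed.

Also, $c_\tau(C)$ equals the sum of $\frac md\operatorname{wind}_\tau(\zeta|_\gamma)$ over $\beta$ minus the same sum over $\alpha$. Substituting into $\operatorname{ind}(C)=2$ gives
$$2=(2g-2+e)+(e-\nu)+F(\alpha)-F(\beta).\qquad ∎$$

## 4. Tame sequences constrain the topology

**Proposition 4.1.** *Let $(\lambda_k)$ be a sequence of contact forms on a closed connected three-manifold $M$. Assume:*

- **(a)** *The sequence is tame and has bounded rotation.*
- **(b)** *We have $\lambda_k=\Phi_k^*(f_k\lambda_*)$ for diffeomorphisms $\Phi_k$, uniformly bounded positive functions $f_k$, and a fixed contact form $\lambda_*$ with $c_1(\ker\lambda_*)$ torsion.*
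- **(c)** *On some open set $W\subset M$, the forms $\lambda_k$ converge in $C^\infty_{\rm loc}$ to a contact form $\lambda_\infty$ that has an injective Reeb trajectory $\mathbb R\to W$.*

*Then $\dim H_1(M;\mathbb F_3)\le1$.*

By Lemma 2.2 we may assume that every $\lambda_k$ is nondegenerate. Let $b,B,\Theta,D$ be the data in (a).

Let $z$ lie on the trajectory in (c), and choose $z_k\to z$ with $z_k$ on no orbit of $\lambda_k$. Choose generic $\lambda_k$-compatible structures $J_k$ that converge in $C^\infty_{\rm loc}$ on $\mathbb R\times W$. For example, slightly perturb the structures that rotate $\ker\lambda_k$ by a right angle in a fixed metric.

We call $\int_Cd\lambda_k$ the *action* of a curve $C$. It equals the total period of the positive ends minus that of the negative ends.

### Step 1. Curves of small action have ends of large total period

**Lemma 4.2.** *For each $E>0$ there is $\delta>0$ with the following property for all large $k$. If a $J_k$-holomorphic curve through $(0,z_k)$ has action less than $\delta$, then its positive ends have total period greater than $E$.*

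*Proof.* Suppose not. Along a subsequence there are curves $C_k$ through $(0,z_k)$ whose actions tend to $0$ and whose positive ends have total period at most $E$.

Let $\mu_k$ be the area measure of $C_k$, given by $ds\wedge\lambda_k+d\lambda_k$. Both summands are nonnegative on $C_k$. By Stokes's theorem,
$$\mu_k([s_0,s_1]\times M)\le E(s_1-s_0)+o(1).$$
Pass to a weak limit $\mu$ on $\mathbb R\times W$. Then $\mu((0,1)\times W)\le E$.

Let $R_k$ be the Reeb field. For $f\in C_c^\infty(\mathbb R\times W)$ write
$$df=(\partial_sf)\,ds+(R_kf)\,\lambda_k+\beta_k .$$
The forms $\beta_k$ are uniformly bounded and vanish on $\partial_s$ and $R_k$. By Cauchy–Schwarz, the integrals of $\beta_k\wedge\lambda_k$ and $\beta_k\wedge ds$ over $C_k$ are bounded by a constant times
$$\mu_k(\operatorname{supp}f)^{1/2}\Big(\int_{C_k}d\lambda_k\Big)^{1/2},$$
which tends to $0$. Applying Stokes's theorem to $f\lambda_k$ and $f\,ds$ now gives
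$$\int\partial_sf\,d\mu=\int R_\infty f\,d\mu=0 .$$
So in any flow box $(t,w)$ with $R_\infty=\partial_t$, we have $\mu=ds\,dt\otimes\mu_0$ for a measure $\mu_0$ on the transverse disc.

By the monotonicity lemma for holomorphic curves, small balls of radius $r$ about $(0,z)$ have $\mu$-measure at least a positive constant times $r^2$. So $\mu_0$ has an atom, of mass $\epsilon>0$ say, at the point corresponding to $z$.

The trajectory segment of length $\ell$ starting at $z$ is embedded, so it lies in a flow box. Hence $E\ge\mu((0,1)\times W)\ge\epsilon\ell$ for every $\ell$. This is impossible. ∎

### Step 2. Constants and a chain of $U$-curves

Fix an integer $m_*\ge3$ such that
$$m_*b>2B,\qquad \|\theta_0\|>\frac2{m_*-1}\quad\text{for all }\theta_0\in\Theta\setminus\{0\}.$$
Call an end *long* if its multiplicity is at least $m_*$, and *short* otherwise. Take $\delta<b$ from Lemma 4.2 with $E=4m_*B+b$.

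By (b) and (E4), each $\lambda_k$ has nonzero classes $\sigma_j$ with $U\sigma_{j+1}=\sigma_j$ and
$$c_{\sigma_{N+1}}(\lambda_k)\le C_0\sqrt N\qquad(N\ge1),$$
where $C_0$ is independent of $k$ and $N$. Put $L=C_0\sqrt N$, and fix $N$ so large that $L>B$ and
$$\tfrac{13}{6}\,(N-L/\delta)>2N+(2D+2)L/b .\tag{4.1}$$

Now fix $k$ so large that Lemma 4.2 applies and every simple orbit $\gamma$ of period at most $L$ satisfies
$$b\le\mathcal A(\gamma)\le B,\qquad|\operatorname{rot}_{\zeta_k}(\gamma)|\le D,\qquad\operatorname{dist}(\theta(\gamma),\Theta)\le\min\Big(\frac bL,\frac1{m_*-1}\Big).$$
For such an orbit, if it is elliptic and $m_*\le m\le L/b$, then
$$\{p^+_{\theta(\gamma)}(m),\,p^-_{\theta(\gamma)}(m)\}\ne\{(m),\,(m-1,1)\}.\tag{4.2}$$
Indeed, otherwise Lemma 3.2 gives $1/m<\|\theta(\gamma)\|<1/(m_*-1)$. The nearest element of $\Theta$ must then be $0$. So $\|\theta(\gamma)\|\le b/L\le1/m$, a contradiction.

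Since $U^N\sigma_{N+1}\neq0$, there are generators $\alpha_0,\dots,\alpha_N$ of action at most $L$ and $U$-curves $\mathcal T_i+C_i$ from $\alpha_{i-1}$ to $\alpha_i$. The actions of the $C_i$ sum to at most $L$. So at most $L/\delta$ of them are $\delta$ or larger.

### Step 3. One of the curves is a cylinder with long ends

For each simple orbit $\gamma$, list its multiplicities in
$$\alpha_0,\ \mathcal T_1,\ \alpha_1,\ \mathcal T_2,\ \dots,\ \mathcal T_N,\ \alpha_N .$$
Write $p^\pm=p^\pm_{\theta(\gamma)}$. By Lemma 3.1:

- a drop from $m$ to $m'$ corresponds to positive ends with multiplicities $p^+(m)\setminus p^+(m')$, and $p^+(m')\subset p^+(m)$;
- a rise from $m'$ to $m$ corresponds to negative ends with multiplicities $p^-(m)\setminus p^-(m')$, and $p^-(m')\subset p^-(m)$.

An *excursion* is a stretch of this list that leaves $0$ and ends at the next return to $0$. Each end of each $C_i$ belongs to at most one excursion.

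**Lemma 4.3.** *An excursion with $x$ long ends and $y$ short ends satisfies $x+3y\ge6$.*

*Proof.* This is clear if $y\ge2$, which covers hyperbolic orbits. So let $\gamma$ be elliptic. The positive ends and the negative ends of an excursion have the same total multiplicity.

Suppose that $y=1$. We must show that $x\ge3$. Equality of the total multiplicities excludes $x\le1$.

If $x=2$, there is a single end of one sign, of multiplicity $m$, and two ends of the other sign. Then $m\ge m_*$, and the excursion rises monotonically to $m$ and falls monotonically to $0$. So one of $p^\pm(m)$ is $(m)$ and the other has two parts. By Lemma 3.2(1) the other is $(m-1,1)$. This contradicts (4.2).

Suppose that $y=0$. We claim that the excursion takes the value $1$. Otherwise all its positive values are at least $2$, so at each of them
$$1\notin p^-(m)\iff1\in p^+(m).$$
The left condition holds after the first rise and is preserved by rises, since no end has multiplicity one. For the same reason, the right condition is preserved by drops. So $1\in p^+(m)$ at every stage, and the list cannot return to $0$. This proves the claim.

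Split the excursion at an occurrence of the value $1$. The part from $0$ to $1$ cannot have just one end, since that end would be short. If it had two ends, it would be $0\to m\to1$ with $p^-(m)=(m)$ and $p^+(m)=(m-1,1)$, contradicting (4.2). So it has at least three ends. Symmetrically, so does the part from $1$ to $0$. Hence $x\ge6$. ∎

**Lemma 4.4.** *Some $C_i$ is a cylinder of action less than $\delta$ with one long positive end and one long negative end.*

*Proof.* Let $C_i$ have genus $g_i$, with $x_i$ long ends and $y_i$ short ends. Let $\nu_i$ be as in Lemma 3.3, and let $\mathcal E$ be the total number of excursions over all orbits.

The sum $\sum\nu_i$ counts all drops to $0$ and rises from $0$. Each excursion accounts for two of these. There is at most one more for each orbit in $\alpha_0$, and at most one more for each orbit in $\alpha_N$. So $\sum\nu_i\le2\mathcal E+2L/b$.

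Sum Lemma 3.3 over $i$. The $F$ terms telescope, and $|F(\alpha_i)|\le(2D+1)L/b$ by (3.1). We obtain
$$\sum_i(g_i+x_i+y_i)-\mathcal E\le2N+(2D+2)L/b .$$
Lemma 4.3 gives $\mathcal E\le\sum_i(x_i/6+y_i/2)$. Therefore
$$\sum_{i=1}^N\Big(g_i+\tfrac56x_i+\tfrac12y_i\Big)\le2N+(2D+2)L/b .\tag{4.3}$$

Consider a curve $C_i$ of action less than $\delta$. By Lemma 4.2, its positive ends and its negative ends each have total period greater than $4m_*B$.

If all its ends of one sign are short, then $y_i\ge5$, and its term in (4.3) is at least $5/2$. Otherwise it has a long end of each sign. Its term is then at least $\frac53+\frac12=\frac{13}6$, unless it has genus zero and no further end.

So if the lemma failed, the left side of (4.3) would be at least $\frac{13}6(N-L/\delta)$. This contradicts (4.1). ∎

### Step 4. The cylinder gives a global surface of section

Let $C$ be the cylinder of Lemma 4.4, with ends at $\gamma_\pm^{m_\pm}$. The orbits $\gamma_\pm$ are elliptic, because they occur in generators with multiplicity greater than one. We check the hypotheses of (E5).

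By (E2), $p^\pm_{\theta(\gamma_\pm)}(m_\pm)=(m_\pm)$. The corresponding lattice paths are single primitive edges, which gives the gcd conditions. Every curve in $\mathcal M_C$ defines a current with $I=2$ between generators, so it is embedded by (E1).

For compactness, take a sequence in $\mathcal M_C/\mathbb R$. By [BEHWZ], a subsequence converges to a holomorphic building of genus zero with one positive and one negative end.

The total action is less than $b$, and every orbit has period at least $b$. So every nonconstant component has a negative end. By exactness it also has a positive end. Since the building has genus zero, it is therefore a chain of nontrivial cylinders. By (E1) each has $I\ge1$. So the chain is a single cylinder, or two cylinders each with $I=1$.

Suppose that there are two, meeting at $\gamma^m$ with $\gamma$ simple. The upper one is embedded and has Fredholm index $1$. Since $\mathrm{CZ}_\tau(\gamma_+^{m_+})$ is odd, $\mathrm{CZ}_\tau(\gamma^m)$ is even, so $\gamma$ is hyperbolic. Then (E2) gives $m\le2$. As $\mathcal A(\gamma)\le L$, we have $\mathcal A(\gamma)\le B$. Thus
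$$2B\ge\mathcal A(\gamma^m)\ge\mathcal A(\gamma_-^{m_-})\ge m_*b>2B,$$
a contradiction. So $\mathcal M_C/\mathbb R$ is compact.

By (E5), $M^\circ=M\setminus(\gamma_+\cup\gamma_-)$ is the mapping torus of an orientation-preserving diffeomorphism of an open annulus.

If this diffeomorphism exchanges the ends, it acts by $-1$ on first homology. Then $H_1(M^\circ;\mathbb F_3)$ has dimension one, and it surjects onto $H_1(M;\mathbb F_3)$.

Otherwise it is isotopic to the identity, and $M^\circ\cong T^2\times\mathbb R$. A punctured tubular neighbourhood of $\gamma_+$ is a neighbourhood of an end of $T^2\times\mathbb R$. Its fundamental group $\mathbb Z^2$ therefore maps onto $\pi_1(M^\circ)=\mathbb Z^2$, hence isomorphically. So the meridian of $\gamma_+$ is primitive in $\pi_1(M^\circ)$, and $\pi_1(M)$ is cyclic.

This proves Proposition 4.1. ∎

## 5. Surgery along closed orbits

**Proposition 5.1.** *Suppose that $(Y,\lambda)$ satisfies the hypotheses of Theorem B, has at least three simple orbits, and has a trajectory that is not closed. Then there is a closed connected three-manifold $M$ with $\dim H_1(M;\mathbb F_3)\ge2$ that carries a sequence of contact forms satisfying (a), (b) and (c) of Proposition 4.1.*

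Since $TY$ is trivial, there is $\Gamma\in H_1(Y)$ such that $c_1(\xi)+2\,\mathrm{PD}(\Gamma)$ is torsion. By Taubes's theorem [T1], any such $\Gamma$ is the total homology class of a finite collection of orbits. This holds without any nondegeneracy assumption.

Choose distinct simple orbits $K_1,\dots,K_n$, with $n\ge3$, that include the simple orbits underlying this collection. Put $W=Y\setminus\bigcup K_i$. Then
$$c_1(\xi)|_W\ \text{is torsion.}\tag{5.1}$$

In Steps 1–3 we work in disjoint tubes around the $K_i$. We describe the construction for one of them, called $K$, with period $T$.

### Step 1. Coordinates

For $w=x+iy\in\mathbb C$, write $a=|w|^2/2$ and $\vartheta=\arg w$.

**Lemma 5.2.** *There are coordinates $(t,w)\in\mathbb R/\mathbb Z\times\{|w|\le r_0\}$ around $K=\{w=0\}$ in which*
$$\lambda=(T-h(t,w))\,dt+a\,d\vartheta,\qquad h=h^{(2)}+O(|w|^3),\tag{5.2}$$
*with*
$$h^{(2)}(t,w)=2\pi\rho\,a+Q(e^{-2\pi i\rho t}w).$$
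*Here $\rho\in[0,1)$. Either $Q=0$, or $\rho\in\{0,\frac12\}$ and $Q$ is a nonzero real quadratic form that vanishes on a line.*

For any function $h$, the form in (5.2) is a positive contact form where $T-h+a\,\partial_ah>0$. Its Reeb field there is
$$\frac{\partial_t+X_h}{T-h+a\,\partial_ah},\qquad X_h=-\partial_yh\,\partial_x+\partial_xh\,\partial_y .\tag{5.3}$$

*Proof of Lemma 5.2.* Parametrize $K$ so that $\lambda(\partial_t)=T$, and choose transverse discs tangent to $\xi$ along $K$. By Moser's argument with parameter $t$, we may assume that $d\lambda$ restricts to $dx\wedge dy$ on each disc. Then $\lambda=H\,dt+a\,d\vartheta+df$ for functions $H$ and $f$, with $f=O(|w|^2)$.

Moving each point along the Reeb flow for time $-f$ removes the term $df$. Since $K$ is an orbit, $H=T+O(|w|^2)$. Put $h=T-H$.

Let $\Psi(t)$ be the linearized flow of $X_h$ at $0$. There are two cases.

- If $\Psi(1)$ is conjugate in $SL_2(\mathbb R)$ to a rotation $e^{2\pi i\rho}$, put $\Psi_0(t)=e^{2\pi i\rho t}$ and $Q=0$.
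- Otherwise $\Psi(1)=\pm\exp A$, where $A\neq0$ is traceless with real eigenvalues. Then $A=X_Q$ for a quadratic form $Q$ that is not definite. Put $\Psi_0(t)=e^{2\pi i\rho t}\exp(tA)$, with $\rho=0$ or $\frac12$ according to the sign.

In both cases $\Psi(1)=S_0\Psi_0(1)S_0^{-1}$ for some $S_0\in SL_2(\mathbb R)$. The path $S(t)=\Psi(t)S_0\Psi_0(t)^{-1}$ is then $1$-periodic.

Substituting $S(t)w$ for $w$ changes $a\,d\vartheta$ only by a quadratic function of $w$ times $dt$. So $\lambda$ keeps the form (5.2). The new linearized flow is $\Psi_0$, which is generated by $h^{(2)}$. ∎

### Step 2. Making the flow a rotation near $K$

Fix a smooth nondecreasing function $\psi:[0,\infty)\to[0,1]$ that is $0$ on $[0,\frac12]$ and $1$ on $[1,\infty)$. For small radii $r_k$ decreasing to $0$, define
$$h_k'=h^{(2)}+\psi(|w|/r_k)\,(h-h^{(2)}),$$
$$h_k=2\pi\rho\,a+\psi(|w|/r_k^2)\,Q(e^{-2\pi i\rho t}w)+\psi(|w|/r_k)\,(h-h^{(2)}).$$
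These functions have the following properties:

- $h'_k\to h$ in $C^2$;
- $h_k=h'_k$ for $|w|\ge r_k^2$;
- $h_k=h$ for $|w|\ge r_k$;
- $h_k=2\pi\rho a$ near $w=0$.

There is also a constant $c$, independent of $k$, such that
$$|h_k|\le c|w|^2,\qquad|d_wh_k|\le c|w|,\qquad|d_w^2h_k|\le c .\tag{5.4}$$

Shrink $r_0$ and discard finitely many $k$, so that $r_1<r_0$ and $|h_k|+|a\,\partial_ah_k|\le T/2$, and likewise for $h_k'$. Replacing $h$ by $h_k'$, respectively $h_k$, in every tube defines contact forms $\lambda_k'$, respectively $\hat\lambda_k$, on $Y$.

By (5.3) and (5.4), along a trajectory of $\hat\lambda_k$ in the tube, $t$ increases at a rate at most $2/T$. Away from $K$ we also have
$$\Big|\frac{d\log|w|}{dt}\Big|\le c,\qquad\Big|\frac{d\vartheta}{dt}\Big|\le c .\tag{5.5}$$

**Lemma 5.3.** *The sequence $(\hat\lambda_k)$ is tame.*

*Proof.* The sequence $(\lambda_k')$ is tame by Lemma 2.2(1). An orbit of $\hat\lambda_k$ that avoids all the sets $\{|w|\le r_k^2\}$ is an orbit of $\lambda'_k$, with the same period and rotation number.

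It remains to consider a simple orbit of period at most $L$ that meets $\{|w|\le r_k^2\}$. By (5.5), for large $k$ it stays in the region $|w|\le r_k^2e^{2cL/T}<r_k/2$. There the substitution $w=e^{2\pi i\rho t}u$ turns the flow into that of the autonomous Hamiltonian
$$G(u)=\psi(|u|/r_k^2)\,Q(u).$$

Suppose that $Q=0$. Then either the orbit is $K$, or $\rho$ is rational with denominator $q$. In the latter case the orbit has period $qT$ and rotation number $0$.

Suppose that $Q\ne0$. Since $\rho\in\{0,\frac12\}$, the path $u(t)$ is periodic. We claim that it is constant.

Where $G\ne0$, the radial derivative of $G$ is nonzero and has the sign of $G$. So on a trajectory with $G\ne0$, the argument of $u$ is strictly monotone. But such a trajectory cannot cross a line on which $Q$ vanishes. Hence it is not periodic.

The set $\{G=0\}$ is the union of a closed disc of rest points and finitely many disjoint rays. It contains no nonconstant periodic trajectory. This proves the claim.

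At a rest point we have $G=0$, and the Hessian of $G$ is degenerate. Indeed, the Hessian vanishes where $\psi=0$. At any other rest point $u$ we have $Q(u)=0$ and $dQ(u)=0$. There the Hessian is a multiple of that of $Q$, which has $u\neq0$ in its kernel.

So the linearized flow of $G$ at a rest point is unipotent. The orbit therefore has period $T$ or $2T$, and rotation number $0$ or $\frac12$.

In all cases, the periods and rotation numbers of these orbits lie in finite sets independent of $k$ and $L$. ∎

### Step 3. Inserting a solid torus

Let $p,q$ be coprime integers with $q>0$ and $p/q>\rho$. We call such a slope *allowed*. Put
$$\varepsilon=\frac{T}{2\pi(p/q-\rho)} .$$
The punctured tube has coordinates $(t,\vartheta,a)$ with $0<a\le r_0^2/2$. Extend the range of $a$ down to $-\varepsilon$, and on $-\varepsilon\le a\le0$ use the form
$$\lambda^{\rm lin}=(T-2\pi\rho a)\,dt+a\,d\vartheta .$$

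The vector field $v=q\,\partial_t+2\pi p\,\partial_\vartheta$ generates a free circle action, and
$$\lambda^{\rm lin}(v)=2\pi(p-q\rho)(a+\varepsilon).$$
Collapse the orbits of $v$ on the torus $a=-\varepsilon$. This turns $\{-\varepsilon\le a\le0\}$ into a solid torus $V$.

The form $\lambda^{\rm lin}$ descends to a smooth contact form on $V$. To see this, choose linear coordinates $t_1,t_2\in\mathbb R/\mathbb Z$ on the torus with $v=\partial_{t_1}$. Define $u\in\mathbb C$ by $\pi|u|^2=\lambda^{\rm lin}(v)$ and $\arg u=2\pi t_1$. Then
$$\lambda^{\rm lin}=\tfrac12|u|^2\,d\arg u+(T'+T''|u|^2)\,dt_2$$
for constants $T'\ne0$ and $T''$. This is smooth and contact at $u=0$.

Do this at every $K_i$, with allowed slopes to be chosen in Step 4. We obtain a closed connected manifold
$$M=W\sqcup V_1\sqcup\dots\sqcup V_n,$$
which is a Dehn surgery on $\bigcup K_i$. Define $\lambda_k$ to be $\hat\lambda_k$ on $W$ and $\lambda^{\rm lin}$ on each $V_i$. This is a smooth contact form, because $h_k=2\pi\rho a$ for small $a>0$.

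The sets $W$ and $V_i$ are invariant under its Reeb flow. On $V$, away from the core, the Reeb field is $T^{-1}(\partial_t+2\pi\rho\,\partial_\vartheta)$, independently of $k$. So the simple orbits in $V$ have at most two periods and two rotation numbers. Together with Lemma 5.3, this shows that **$(\lambda_k)$ is tame**.

On any compact subset of $W$ we have $\lambda_k=\lambda$ for large $k$. A non-closed trajectory of $\lambda$ lies in $W$. So **(c) holds**.

### Step 4. Choosing the slopes

**Lemma 5.4.** *The allowed slopes can be chosen so that $\dim H_1(M;\mathbb F_3)\ge2$ and the core of every $V_i$ is zero in $H_1(M;\mathbb Q)$.*

*Proof.* Let $Z$ be the compact exterior of $\bigcup K_i$. For a field $\mathbb F$, the space
$$H_1(\partial Z;\mathbb F)=\bigoplus_iH_1(\partial_iZ;\mathbb F)$$
is an orthogonal sum of symplectic planes under the intersection form $\omega=\sum\omega_i$. By Poincaré–Lefschetz duality, the kernel $\mathcal L_{\mathbb F}$ of the map to $H_1(Z;\mathbb F)$ is Lagrangian, of dimension $n$.

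Let $s_i\in H_1(\partial_iZ;\mathbb Z)$ be the primitive class of the $i$th slope. Let $\mathcal S_{\mathbb F}$ be the $n$-dimensional span of the $s_i$. We have $H_1(M;\mathbb F)=H_1(Z;\mathbb F)/\langle s_1,\dots,s_n\rangle$. So the image of $H_1(\partial Z;\mathbb F)$ in $H_1(M;\mathbb F)$ has dimension
$$2n-\dim(\mathcal L_{\mathbb F}+\mathcal S_{\mathbb F})=\dim(\mathcal L_{\mathbb F}\cap\mathcal S_{\mathbb F}).\tag{5.6}$$
This image contains the classes of the cores. It therefore suffices to make (5.6) at least $2$ over $\mathbb F_3$, and $0$ over $\mathbb Q$.

*Over $\mathbb F_3$.* Since $n\ge3$, there is a nonzero $v\in\mathcal L_{\mathbb F_3}$ whose last component $v_n$ is zero. The $n-2$ linear conditions
$$\omega_i(v_i,v_i')=0\qquad(1\le i\le n-2)$$
cut out a subspace of $\mathcal L_{\mathbb F_3}$ of dimension at least $2$. Choose $v'$ in this subspace, independent of $v$.

We have $\omega_n(v_n,v'_n)=0$ because $v_n=0$. Then $\omega_{n-1}(v_{n-1},v'_{n-1})=0$ because $\omega(v,v')=0$. So for every $i$, some line $\ell_i\subset H_1(\partial_iZ;\mathbb F_3)$ contains both $v_i$ and $v_i'$.

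If each $s_i$ reduces to a generator of $\ell_i$, then $v,v'\in\mathcal S_{\mathbb F_3}$, and (5.6) is at least $2$. Each line is realized by infinitely many allowed slopes: use $(p,1)$ or $(p,3)$ with $p$ large in a suitable residue class.

*Over $\mathbb Q$.* Choose the $s_j$ successively from these infinite sets. Suppose that $\mathcal S'=\operatorname{span}_{\mathbb Q}(s_1,\dots,s_{j-1})$ meets $\mathcal L_{\mathbb Q}$ trivially.

The intersection of $H_1(\partial_jZ;\mathbb Q)$ with $\mathcal L_{\mathbb Q}+\mathcal S'$ is isotropic. Indeed, let $e,e'$ lie in it, and choose $s,s'\in\mathcal S'$ with $e+s,\,e'+s'\in\mathcal L_{\mathbb Q}$. Then
$$0=\omega(e+s,e'+s')=\omega(e,e').$$
So this intersection contains at most one slope, and we choose $s_j$ outside it. After $n$ steps, $\mathcal L_{\mathbb Q}\cap\mathcal S_{\mathbb Q}=0$. ∎

Fix such slopes. On $W$, the plane field $\ker\lambda_1$ is homotopic to $\xi$, by linear interpolation between $h_1$ and $h$. By (5.1), the rational Poincaré dual of $c_1(\ker\lambda_1)$ is a combination of the cores of the $V_i$. These vanish rationally. Hence **$c_1(\ker\lambda_1)$ is torsion**.

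### Step 5. Uniform size

On each punctured tube put $H_k=T-h_k\in[T/2,3T/2]$, and define
$$\kappa_k(t,\vartheta,a)=(t,\vartheta,a/H_k).$$
We have
$$\partial_a(a/H_k)=\frac{T-h_k+a\,\partial_ah_k}{H_k^2}>0 .$$
Also $\kappa_k=\kappa_1$ near $a=0$ and near $|w|=r_0$. So all the $\kappa_k$ are diffeomorphisms onto the same region. The maps $\Phi_k=\kappa_1^{-1}\circ\kappa_k$ extend by the identity to diffeomorphisms of $M$.

On the tubes, $\lambda_k=H_k\cdot\kappa_k^*(dt+a\,d\vartheta)$. Therefore
$$\lambda_k=\Phi_k^*(f_k\lambda_1),$$
where $f_k=(H_k\circ\Phi_k^{-1})/H_1\le3$ on the tubes and $f_k=1$ elsewhere. So **(b) holds**, with $\lambda_*=\lambda_1$.

### Step 6. Bounded rotation

Choose a rational framing $\zeta_1$ of $\ker\lambda_1$, and let $\zeta_k=\Phi_k^*\zeta_1$. Let $B$ be the tameness constant. In each tube put $r'=\frac12r_0e^{-2cB/T}$.

Let $M'$ be the compact complement in $M$ of the regions $\{0<|w|<r'\}\subset W$. On $M'$, both $\lambda_k$ and $\zeta_k$ are independent of $k$ for large $k$. By compactness, $\operatorname{rot}_{\zeta_k}$ is uniformly bounded on orbits of period at most $B$ contained in $M'$.

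Any other orbit $\gamma$ of period at most $B$ lies in a punctured tube, by (5.5). Its degrees in $t$ and in $\vartheta$ are bounded independently of $k$, again by (5.5) and the bound on the rate of increase of $t$.

Project $\ker\lambda_k$ along the Reeb field to the planes $\{dt=0\}$, and let $\tau$ be the trivialization given by $\partial_x$. The vector field $\partial_a$ is tangent both to $\ker\lambda_k$ and to these planes. We have three uniform bounds.

- The number $\theta_\tau(\gamma)$ is bounded, by the Hessian bound in (5.4).
- The winding of $\partial_a$ relative to $\tau$ is the $\vartheta$-degree of $\gamma$, which is bounded.
- The winding of $\zeta_k$ relative to $\partial_a$ along loops in the punctured tube is a homomorphism on its first homology. This homomorphism is independent of $k$, since $\Phi_k$ preserves $t$, $\vartheta$ and the direction of $\partial_a$. So its value on $\gamma$ is bounded.

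These bounds control $\operatorname{rot}_{\zeta_k}(\gamma)$. So **(a) holds**, and Proposition 5.1 is proved. ∎

## 6. Proofs of the main results

*Theorem B.* Suppose that some trajectory is not closed. If there were at least three simple orbits, Propositions 4.1 and 5.1 would contradict each other. So there are at most two. There are at least two by [CH]. ∎

*Theorem A.* If there are finitely many simple orbits, then the hypotheses of Theorem B hold and some trajectory is not closed. So there are exactly two. ∎

*Corollary C.* By [CHHL1, Theorem 1.2, Corollary 1.3 and Theorem 1.5], if there are exactly two simple orbits, then both are irrationally elliptic, $Y$ is $S^3$ or a lens space, and $\xi$ is tight. Now apply Theorem A. ∎

*Corollary D.* Suppose that all simple periods are at most $B$, and let $\varphi^t$ be the Reeb flow. Periods are bounded away from zero, so
$$\{(y,t)\in Y\times(0,B]:\varphi^t(y)=y\}$$
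is a compact semianalytic set. It therefore has finitely many components.

A simple orbit $\gamma$ whose linearized return map has non-real eigenvalues is nondegenerate, so $\gamma\times\{\mathcal A(\gamma)\}$ is one of these components. Hence there are finitely many such orbits, and Theorem B applies. ∎
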